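\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{Global well-posedness in $L^2$ for periodic mass-critical
Schr\"odinger equations with logarithmic phase noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

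\begin{document}
\maketitle

\begin{abstract}
The mass-critical nonlinear Schr\"odinger equations on $\T$ and $\T^2$
cannot be solved by iteration in the critical space $L^2$, and on $\T^2$
the flow is not uniformly continuous there. We prove that a linear,
mass-conserving noise of arbitrarily small intensity removes this
obstruction. The noise rotates the Fourier coefficients by independent
Brownian phases, with rate of order $\log|n|$ at frequency $n$. The
resulting equation is globally well posed for all $L^2$ data in the
defocusing case, and below the ground state mass in the focusing case.
The solution depends on the datum in a Lipschitz way in mean square, and
the critical spacetime integral has all exponential moments. On $\T^2$
the logarithm is the exact threshold: for rates $o(\log|n|)$, uniform
continuity fails. In dimensions $d\ge3$ the global theory holds for rates
of order $|n|$. The proof bounds the stochastic convolution by the mass
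alone, and combines this with a new large-data estimate for a weakly
damped equation.
\end{abstract}

\section{Introduction and main results}

This paper concerns the effect of conservative noise on the periodic
mass-critical nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
 i\partial_tw+\Delta w=F(w),\qquad F(w)=\mu|w|^{p-2}w,\qquad p=2+\frac4d,
\end{equation}
on $\T^d=(\R/2\pi\Z)^d$. The equation is defocusing for $\mu=1$ and
focusing for $\mu=-1$. On $\R^d$ its scaling preserves the norms of
$L^2_x$ and $L^p_{t,x}$, and the Cauchy theory rests on the Strichartz
estimate between these spaces. On the torus that estimate is false,
because waves refocus at rational times. We ask whether a linear noise
that conserves the mass can restore a large-data theory in $L^2(\T^d)$,
and how weak such a noise can be.

On $\R^d$, Dodson proved global spacetime bounds for all defocusing
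$L^2$ solutions \cite{Do12,Do16a,Do16b} and for focusing solutions below
the ground state mass \cite{Do15}. The periodic theory begins with
Bourgain \cite{Bo}, who obtained local well-posedness in $H^s$, $s>0$,
for $d=1,2$, and found a logarithmic divergence in the critical
Strichartz estimate. The loss is at most an arbitrarily small power of
the frequency \cite{BD}, and its exact logarithmic order was determined
in \cite{HK1,DFGGL,Wei}. Kishimoto \cite{Ki} showed that iteration in
$L^2$ fails for $d=1,2$. On $\T^2$, Herr and Kwak proved a lossless
estimate on time intervals of length $1/\log N$ at frequency $N$
\cite{HK1}, and then large-data global well-posedness for every $s>0$
\cite{HK2}. They also proved that at $s=0$ the flow is not locally
uniformly continuous and the mass does not control the $L^4$ norm. On
the circle, global well-posedness for $s>0$ is due to Skouloudis and Yu
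\cite{SY} for small mass, and to Xu, Yang and Zhang \cite{XYZ} for large
mass. The critical space is excluded from all these global results.

Critical stochastic equations have mainly been treated on $\R^d$. Fan
and Xu \cite{FX}, Oh and Okamoto \cite{OO} and Zhang \cite{Zh} obtain
global solutions with Gaussian noise, and Liu, Xu, Yang and Zhang
\cite{LXYZ} treat the energy-critical equation with Marcus noise. These
works combine a bound for the mass or energy with comparison to a
deterministic solution on intervals where the noise is small. We use the
same principle. In their setting, however, the deterministic critical
theory is available, whereas here it fails and the noise has to supply
the missing estimate. The theory of Cheung and Mosincat \cite{CM} on tori
concerns subcritical regularity.

Several regularizing effects of noise on NLS are known. Strong
nonconservative noise prevents blow-up with high probability for the
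critical equations on $\R^d$ \cite{SZZ}. White noise dispersion conserves
the mass and gives global solutions of the quintic equation on the line
\cite{DT}; see also \cite{CG}. For the periodic endpoint the known result
is negative. Stewart \cite{St} proved that the obstruction in $L^2(\T)$
persists under white noise dispersion; see also the discussion in
\cite{Ro}.

We consider a noise that acts on the phase of each Fourier coefficient:
\begin{equation}\label{snls}
 \mathrm du=i\bigl(\Delta u-F(u)\bigr)\dd t
 +i\sum_{n\in\Z^d}\sqrt{2\gamma_n}\,\widehat u(n)e_n\circ\mathrm d\beta_n,
 \qquad u(0)=u_0 .
\end{equation}
Here $e_n=(2\pi)^{-d/2}e^{in\cdot x}$, $\widehat u(n)=\langle u,e_n\rangle$,
the $\beta_n$ are independent real Brownian motions, and $\gamma_n\ge0$.
Phase noises of this kind were used in wave turbulence by Faou \cite{Fa}
and by Staffilani and Tran \cite{ST}. The linear flow of \eqref{snls}
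preserves every $|\widehat u(n)|$. It is therefore unitary on every
Sobolev space, and it neither smooths nor dissipates.

Our main result is that the rates $\gamma_n=\nu\log(1+|n|)$, with any
$\nu>0$, give a large-data theory in $L^2(\T)$ and $L^2(\T^2)$. On $\T^2$
we prove that no rate of smaller order does so.

\subsection{The model and the main statements}

Fix a filtered probability space $(\Omega,\cF,(\cF_t),\PP)$ satisfying
the usual conditions, carrying independent $(\cF_t)$-Brownian motions
$\beta_n$. Put $M_*=\infty$ if $\mu=1$. If $\mu=-1$, put
$M_*=\|Q\|_{L^2(\R^d)}^2$, where $Q$ is the ground state of
$\Delta Q-Q+Q^{p-1}=0$. For $r\ge2$, let
\[
 \ell(r)=\log r\quad(d=1,2),\qquad \ell(r)=r\quad(d\ge3).
\]

\begin{assumption}\label{ass}
There are $\kappa\ge1$ and a nondecreasing function $\omega\ge\ell$ on
$[2,\infty)$, with $\omega(r)/r^2$ nonincreasing, such that
\[
 \kappa^{-1}\omega(2+|n|)\le1+\gamma_n\le\kappa\,\omega(2+|n|),
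 \qquad n\in\Z^d .
\]
\end{assumption}

For $d\le2$ this covers $\gamma_n=\nu\log(1+|n|)$ and
$\gamma_n=\nu|n|^\alpha$ with $0<\alpha\le2$. For $d\ge3$ it covers
$1\le\alpha\le2$. In each case $\nu>0$ is arbitrary, and any finite set
of modes may be left unforced.

We write $\|\cdot\|_2$ for the $L^2(\T^d)$ norm and set
\[
 Y(I)=L^p(I\times\T^d),\quad X(I)=C(I;L^2(\T^d))\cap Y(I),\quad
 \|u\|_{X(I)}=\sup_{t\in I}\|u(t)\|_2+\|u\|_{Y(I)} .
\]
Let $U_n(t)=\exp\bigl(-i|n|^2t+i\sqrt{2\gamma_n}\,\beta_n(t)\bigr)$. A
\emph{solution} of \eqref{snls} on $[0,\tau)$ is an adapted process whose
paths almost surely belong to $X([0,T])$ for all $T<\tau$ and satisfy
\begin{equation}\label{mild}
 \widehat u(t,n)=U_n(t)\Bigl(\widehat u_0(n)
 -i\int_0^t\overline{U_n(s)}\,\widehat{F(u)}(s,n)\dd s\Bigr),
 \qquad n\in\Z^d,\quad t<\tau .
\end{equation}
It is global if $\tau=\infty$ almost surely.

\begin{theorem}\label{thm:global}
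Let Assumption~\ref{ass} hold. For every $u_0\in L^2(\T^d)$ with
$\|u_0\|_2^2<M_*$, equation \eqref{snls} has a pathwise unique global
solution. Almost surely, $\|u(t)\|_2=\|u_0\|_2$ for all $t\ge0$.

Let $M<M_*$ and $T,a>0$. If $u$ and $\widetilde u$ are the solutions with
data $u_0$ and $\widetilde u_0$ of mass at most $M$, then
\begin{align}
 \E\exp\bigl(a\|u\|_{Y([0,T])}^p\bigr)&\le C(M,T,a),\label{expmoment}\\
 \E\|u-\widetilde u\|_{X([0,T])}^2
   &\le C(M,T)\,\|u_0-\widetilde u_0\|_2^2 .\label{lipschitz}
\end{align}
\end{theorem}

\begin{remark}
On $\T^2$, both \eqref{expmoment} and \eqref{lipschitz} are false without
noise, even for small mass \cite[Corollaries~1.6 and~1.7]{HK2}.
Theorem~\ref{thm:global} is thus a regularization by noise at the
scaling-critical regularity. It holds with probability one, for every
datum in the stated mass range and for fixed noise of any intensity.

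The large-data input is \cite{HK2} for $d=2$ and \cite{Do12,Do15} for
$d\ge3$. The case $d=1$, and only that case, uses the recent preprint
\cite{XYZ}. The function $\ell$ is determined by the time scale in
Lemmas~\ref{lem:free} and~\ref{lem:undamped}. We do not claim that it is
optimal for $d\ge3$.
\end{remark}

Let $\Gamma$ be the Fourier multiplier with symbol $\gamma_n$, and let
$D(t)=e^{t(i\Delta-\Gamma)}$. The main deterministic step is the
following estimate.

\begin{proposition}\label{prop:damped}
Let Assumption~\ref{ass} hold and let $M<M_*$. There are $B<\infty$ and
$\delta>0$ with the following property. Let $I=[a,b]$ have length at most
one, let $\|f\|_2^2\le M$, and let $u,z\in Y(I)$ satisfy
\begin{equation}\label{damped}
 u(t)=D(t-a)f-i\int_a^tD(t-s)F(u(s))\dd s+z(t),
 \qquad \|z\|_{Y(I)}\le\delta .
\end{equation}
Then $\|u\|_{Y(I)}\le B$.
\end{proposition}

\begin{remark}
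For $z=0$ and $d\le2$, this says that a logarithmic damping is enough for
the mass to control the critical norm. When $\Gamma=-\nu\Delta$, such a
bound follows from the dissipation identity and the Gagliardo--Nirenberg
inequality. A logarithmic damping is negligible on the time scale of a
concentrating wave, so that argument is unavailable.
\end{remark}

\begin{theorem}\label{thm:sharp}
Let $d=2$, $\mu=\pm1$, and suppose that $\gamma_n/\log|n|\to0$ as
$|n|\to\infty$. For every $m>0$ there are $c>0$, times $t_j\to0$ and
smooth data $f_j,\widetilde f_j$ with
\[
 \|f_j\|_2,\ \|\widetilde f_j\|_2\le m,\qquad
 \|f_j-\widetilde f_j\|_2\longrightarrow0,
\]
whose solutions $u_j,\widetilde u_j\in C([0,\infty);H^3(\T^2))$ satisfy
\[
 \PP\bigl(\|u_j(t_j)-\widetilde u_j(t_j)\|_2\ge c\bigr)\longrightarrow1 .
\]
\end{theorem}

\begin{remark}
For $\gamma_n=\nu(\log(2+|n|))^\theta$ on $\T^2$, the two theorems show
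that the solution map is uniformly continuous in probability on small
$L^2$ balls if and only if $\theta\ge1$. Theorem~\ref{thm:sharp} makes no
assertion about mere continuity below the threshold.
\end{remark}

\subsection{Proof strategy and notation}

In It\^o form, \eqref{snls} contains the damping $-\Gamma u$ and a
martingale term which returns exactly the mass that the damping removes.
Writing a conservative equation with the semigroup of its It\^o
correction is familiar from transport noise \cite{FL,FGL}. There the
martingale term is made small by a scaling limit of the noise. Here the
noise is fixed, and the martingale term is not small in $L^2$. It is,
however, a sum of characters driven by independent Brownian motions. Its
$L^p$ moment is therefore controlled by the mass, with a factor that
vanishes with the length of the time interval.

It remains to prove Proposition~\ref{prop:damped}. The total dissipation
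is bounded by the mass, so a unit interval splits into boundedly many
short intervals $J$ with small dissipation. At some time of $J$, the
damped solution is close in $L^2$ to a function with frequencies at most
$K$, where $|J|\omega(K)$ is small. The undamped solution with this datum
is controlled for a time of order $1/\ell(K)$, which covers $J$. The
selected time may lie anywhere in $J$, so we must compare the two
solutions backward as well as forward. The damped equation cannot be
solved backward, but the smallness of the dissipation makes the backward
estimate possible.

Section~\ref{sec:estimates} collects the estimates, and
Section~\ref{sec:local} constructs local solutions.
Proposition~\ref{prop:damped} and Theorem~\ref{thm:global} are proved in
Section~\ref{sec:global}, and Theorem~\ref{thm:sharp} in
Section~\ref{sec:sharp}.

Equations and Duhamel formulas are understood for each Fourier
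coefficient. The projection onto the frequencies in $[-K,K]^d$ is $P_K$.
It converges strongly to the identity on $L^q$ for $1<q<\infty$. We write
$L^q(I)$ for $L^q(I\times\T^d)$, $p'=p/(p-1)$, and
$\cN(I)=L^{p'}(I)+L^1(I;L^2(\T^d))$. H\"older's inequality gives
$\int_I|\langle G,r\rangle|\dd t\le\|G\|_{\cN(I)}\|r\|_{X(I)}$ and
\begin{equation}\label{Fdiff}
 \|F(u)-F(v)\|_{L^{p'}(I)}
 \le C\bigl(\|u\|_{Y(I)}+\|v\|_{Y(I)}\bigr)^{p-2}\|u-v\|_{Y(I)} .
\end{equation}
Constants may depend on $d$ and on the rates. Assumption~\ref{ass} is in
force in Sections~\ref{sec:estimates}--\ref{sec:global}. It implies that
$\omega$ is continuous and unbounded.

\section{Deterministic and stochastic estimates}\label{sec:estimates}

The first two lemmas contain the facts about the undamped equation that
are needed for Theorem~\ref{thm:global}.

\begin{lemma}\label{lem:free}
If $K\ge2$ and $|I|\le1/\ell(K)$, then
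$\|e^{it\Delta}P_Kf\|_{Y(I)}\le C\|f\|_2$.
\end{lemma}

\begin{proof}
After splitting $I$ into boundedly many intervals, this is
\cite[Theorem~1.2]{HK1} for $d=2$ and \cite[Theorem~1.2(i)]{XYZ} for
$d=1$. For $d\ge3$, the semiclassical estimate of \cite{BGT} gives the
bound for a dyadic piece of frequency $N$ on intervals of length
$O(1/N)$. The Littlewood--Paley inequality sums the pieces.
\end{proof}

\begin{lemma}\label{lem:undamped}
For $M<M_*$ there is $A=A(M)\ge1$ with the following property. For every
$\eps>0$ there are $c>0$ and $K_0\ge2$ such that, if $K\ge K_0$,
$\phi=P_K\phi$, $\|\phi\|_2^2\le M$ and $J=[-c/\ell(K),c/\ell(K)]$, then
some $w\in C(J;H^1(\T^d))$ satisfies
\begin{gather}
 \|w\|_{Y(J)}\le A,\qquad \sup_J\|w\|_2\le A,\qquad
 \sup_J\|\nabla w\|_2\le AK,\label{w:bounds}\\
 \|w(0)-\phi\|_2+\|\partial_tw-i\Delta w+iF(w)\|_{\cN(J)}\le\eps .
 \label{w:error}
\end{gather}
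\end{lemma}

\begin{proof}
Let $d\le2$, and let $w$ be the solution of \eqref{nls} with datum
$\phi$. By Bernstein's inequality, its energy
$\frac12\|\nabla w\|_2^2+\frac\mu p\|w\|_{L^p}^p$ is at most $C_MK^2$.
This gives the gradient bound when $\mu=1$. When $\mu=-1$, use
\[
 \frac2p\|f\|_{L^p}^p\le(1+\theta)
 \Bigl(\frac{\|f\|_2^2}{M_*}\Bigr)^{2/d}\|\nabla f\|_2^2
 +C_\theta\|f\|_2^p,\qquad\theta>0 .
\]
To obtain this inequality, apply Weinstein's inequality \cite{We} to
$\chi f$, where $\chi$ is a cutoff to a fundamental cube that equals one
except near its boundary, and average over the position of the cube.

For $d=2$, Herr and Kwak prove that
\[
 \|w\|_{Y([0,T])}\le C_M
 \Bigl(1+\bigl((2^{C_MT}-1)\log(2+\|\phi\|_{H^1})\bigr)^{1/4}\Bigr).
\]
This is \cite[(7.39)]{HK2} with $s=1$, the precise form of the bounds in
their Theorems~1.1 and~1.2. For $d=1$, Xu, Yang and Zhang prove that
$\|w\|_{Y([0,c_M/\log R])}\le C_M$ whenever $R$ is large and
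$\|\phi\|_{H^1}\le R$; see \cite[Sections~1.2 and~4]{XYZ}. Since
$\|\phi\|_{H^1}\le C_MK$, these bounds and time reversal give
\eqref{w:bounds}. The left side of \eqref{w:error} is zero.

Let $d\ge3$. We cut the torus where the mass is small, as in \cite{KVZ}.
Let $\rho>0$ be small, $c=\rho^2$ and $K\ge1/\rho$. By averaging over
translations, we may assume that $\phi$ has mass at most $C\rho M$ within
distance $3\rho$ of the boundary of $\mathcal C=(-\pi,\pi)^d$. Choose
$\chi\in C_c^\infty(\mathcal C)$ with $0\le\chi\le1$ and
$|\nabla^k\chi|\le C\rho^{-k}$ for $k\le2$, equal to one at distance at
least $\rho$ from $\partial\mathcal C$. Let $W$ solve \eqref{nls} on
$\R^d$ with datum $\chi\phi$. Dodson's theorems \cite{Do12,Do15} give
$\|W\|_{L^p(\R\times\R^d)}\le C_M$. The endpoint Strichartz estimate
\cite{KT} and conservation of energy then give
\[
 \|W\|_{L^2_tL^{2d/(d-2)}_x}\le C_M,\qquad
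 \sup_t\|\nabla W(t)\|_{L^2(\R^d)}\le C_MK .
\]
Thus the periodic extension $w$ of $\chi W$ satisfies \eqref{w:bounds},
with $A$ independent of $\rho$.

Choose a smooth $0\le\varphi\le1$ on $\R^d$ with
$|\nabla\varphi|\le C/\rho$, equal to one on $\{\chi\ne1\}$ and to zero
at the points of $\mathcal C$ at distance at least $3\rho$ from
$\partial\mathcal C$. The local mass identity gives
$|\frac{\mathrm d}{\mathrm dt}\int\varphi|W|^2|\le C_MK/\rho$. Hence
$\int_{\{\chi\ne1\}}|W(t)|^2\le C_M\rho$ on $J$. Interpolation with the
endpoint norm yields
\[
 \|W\|_{L^p(J\times\{\chi\ne1\})}\le C_M\rho^{1/2-1/p}.
\]
The error in the equation for $w$ is
\[
 -i(2\nabla\chi\cdot\nabla W+W\Delta\chi)
 +i\bigl(F(\chi W)-\chi F(W)\bigr).
\]
The first term has $L^1(J;L^2)$ norm at most
$C_M(c/K)(K/\rho)=C_M\rho$. The second is bounded by
$|W|^{p-1}\mathbf 1_{\{\chi\ne1\}}$, so its $L^{p'}$ norm tends to zero
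with $\rho$. Finally,
$\|w(0)-\phi\|_2=\|(1-\chi^2)\phi\|_2\le C_M\rho^{1/2}$. A small $\rho$
gives \eqref{w:error}.
\end{proof}

We next show that the damped propagator satisfies lossless estimates on
unit intervals.

\begin{lemma}\label{lem:strichartz}
Let $I=[a,b]$ with $|I|\le1$, and let $f\in L^2(\T^d)$, $G\in\cN(I)$ and
$g\in L^2(I)$. Then
\[
 r(t)=D(t-a)f+\int_a^tD(t-s)\bigl(G+\Gamma^{1/2}g\bigr)(s)\dd s
\]
belongs to $X(I)$ and satisfies
\begin{gather}
 \|r\|_{X(I)}+\|\Gamma^{1/2}r\|_{L^2(I)}
 \le C\bigl(\|f\|_2+\|G\|_{\cN(I)}+\|g\|_{L^2(I)}\bigr),\label{str}\\
 \|r(t)\|_2^2+2\int_a^t\|\Gamma^{1/2}r\|_2^2\dd s
 =\|f\|_2^2+2\Re\int_a^t
 \bigl(\langle G,r\rangle+\langle g,\Gamma^{1/2}r\rangle\bigr)\dd s .
 \label{dissipation}
\end{gather}
\end{lemma}

\begin{proof}
It suffices to treat data with finitely many Fourier modes, with
constants independent of their number. The general case follows by
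applying \eqref{str} to $(P_K-P_{K'})r$. For finitely many modes,
\eqref{dissipation} follows by differentiation. We may take $a=0$.

Consider first the homogeneous term. Suppose that $f$ has frequencies in
$\{N\le2+|n|\le4N\}$, where $N\ge2$. On this set the symbol of
$\Gamma_1=1+\Gamma$ lies between $\omega(N)/\kappa$ and
$16\kappa\omega(N)$. We have
\[
 D(t)f=e^t\int_t^\infty e^{it\Delta}\Gamma_1e^{-s\Gamma_1}f\dd s .
\]
The interval $I_k=[k/\omega(N),(k+1)/\omega(N)]\cap[0,1]$ has length at
most $C/\ell(4N)$. Minkowski's inequality and Lemma~\ref{lem:free} give
\[
 \|D(\cdot)f\|_{Y(I_k)}
 \le C\int_{k/\omega(N)}^\infty\|\Gamma_1e^{-s\Gamma_1}f\|_2\dd s
 \le C\kappa^2e^{-k/\kappa}\|f\|_2 .
\]
Sum over $k\ge0$. Since $p\ge2$, the Littlewood--Paley inequality then
gives, for all $f$,
\begin{equation}\label{hom}
 \|D(\cdot)f\|_{Y([0,1])}\le C\|f\|_2 .
\end{equation}
The same proof applies to the adjoint $D(t)^*$. Minkowski's inequality
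now treats forcing in $L^1(I;L^2)$.

It remains to consider $f=0$ and a single forcing term $h$. Either $h=G$
and $q=p'$, or $h=g$ and $q=2$. In both cases
\begin{equation}\label{supbound}
 \sup_I\|r\|_2\le C\|h\|_{L^q(I)} .
\end{equation}
For $G$ this is the dual of \eqref{hom} for $D(t)^*$, and for $g$ it
follows from \eqref{dissipation}. We conclude by the halving argument of
Christ and Kiselev \cite{CK}. Fix the finite set of modes. Let
$\Lambda<\infty$ be the best constant in
$\|r\|_{Y(I)}\le\Lambda\|h\|_{L^q(I)}$ over all intervals of length at
most one. Split $I$ at a time $t_1$ that divides $\|h\|_{L^q(I)}^q$
equally. On the second part, $r$ is the sum of $D(t-t_1)r(t_1)$ and the
Duhamel integral from $t_1$. By \eqref{hom} and \eqref{supbound},
\[
 \Lambda\le2^{1/p-1/q}\Lambda+C .
\]
Since $q<p$, this bounds $\Lambda$ independently of the modes. The bound
for $\Gamma^{1/2}r$ follows from \eqref{dissipation}.
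\end{proof}

In the following stability estimate, the time $s$ is an arbitrary point
of the interval.

\begin{lemma}\label{lem:stability}
For every $A\ge1$ there is $\eps_0>0$ with the following property. Let
$I$ be a compact interval with $|I|\le1$, and let $v,w\in X(I)$ satisfy
\[
 \partial_tv=(i\Delta-\Gamma)v-iF(v)+R_1,\qquad
 \partial_tw=i\Delta w-iF(w)+R_2,\qquad \|w\|_{Y(I)}\le A .
\]
Suppose that, for some $s\in I$, each of the quantities
\[
 \|v(s)-w(s)\|_2,\quad\|R_1\|_{\cN(I)},\quad\|R_2\|_{\cN(I)},\quad
 \|\Gamma^{1/2}v\|_{L^2(I)},\quad\|\Gamma^{1/2}w\|_{L^2(I)}
\]
is at most $\eps_0$. Then $\|v-w\|_{Y(I)}\le1$.
\end{lemma}

\begin{proof}
The difference $r=v-w$ solves the equation of Lemma~\ref{lem:strichartz}
with
\[
 G=-i\bigl(F(v)-F(w)\bigr)+R_1-R_2,\qquad g=-\Gamma^{1/2}w .
\]
Let $J=[a,b]\subset I$. By \eqref{str},
\begin{equation}\label{forward}
 \|r\|_{X(J)}\le C\bigl(\|r(a)\|_2+\|G\|_{\cN(J)}+\eps_0\bigr).
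\end{equation}
By \eqref{dissipation},
\begin{align*}
 \|r(a)\|_2^2&=\|r(b)\|_2^2
 +2\Re\int_J\bigl(\langle\Gamma^{1/2}v,\Gamma^{1/2}r\rangle
                  -\langle G,r\rangle\bigr)\dd t\\
 &\le\|r(b)\|_2^2+4\eps_0^2+2\|G\|_{\cN(J)}\|r\|_{X(J)} .
\end{align*}
Insert this in \eqref{forward} and absorb $\|r\|_{X(J)}$ by Young's
inequality. It follows that \eqref{forward} also holds with $r(b)$ in
place of $r(a)$. Let $m$ be the value of $\|r\|_2$ at either endpoint of
$J$. With \eqref{Fdiff} we obtain
\begin{equation}\label{twosided}
 \|r\|_{X(J)}\le C_1(m+\eps_0)
 +C_1\bigl(\|w\|_{Y(J)}+\|r\|_{Y(J)}\bigr)^{p-2}\|r\|_{Y(J)} .
\end{equation}

Choose $0<\eta\le1$ with $C_1(2\eta)^{p-2}\le1/2$. Partition $I$ into at
most $k_0=2+(A/\eta)^p$ intervals on which $w$ has $Y$ norm at most
$\eta$, with $s$ among the endpoints. Suppose that one of these intervals
has an endpoint at which $2C_1(m+\eps_0)<\eta$. Let $J$ grow from this
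endpoint. As long as $\|r\|_{Y(J)}\le\eta$, inequality \eqref{twosided}
gives
\[
 \|r\|_{X(J)}\le2C_1(m+\eps_0)<\eta .
\]
By continuity this holds on the whole interval. Proceeding from $s$ in
both directions, we bound the $X$ norm on the $k$th interval by
$2(2C_1+1)^k\eps_0$. All steps are justified, and the lemma follows, if
$2k_0(2C_1+1)^{k_0}\eps_0<\eta$.
\end{proof}

We turn to the noise. For a progressively measurable $L^2$-valued process
$h$, define
\begin{equation}\label{Zdef}
 Z[h](t)=i\sum_n\sqrt{2\gamma_n}\,e_n
 \int_0^te^{-(t-s)(i|n|^2+\gamma_n)}\,\widehat h(s,n)\dd\beta_n(s).
\end{equation}
The rates are unbounded, but the next estimate involves no derivative of
$h$.

\begin{lemma}\label{lem:convolution}
If the right side below is finite, then \eqref{Zdef} converges in
$L^p(\Omega;Y([0,T]))$, and
\[
 \E\|Z[h]\|_{Y([0,T])}^p\le C\,\E\int_0^T\|h(s)\|_2^p\dd s .
\]
The constant depends only on $d$.
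\end{lemma}

\begin{proof}
It suffices to treat finitely many modes. Fix $(t,x)$. The $\beta_n$ are
independent and $|e_n|$ is constant. The Burkholder--Davis--Gundy
inequality therefore gives $\E|Z[h](t,x)|^p\le C\,\E V(t)^{p/2}$, where
\[
 V(t)=\sum_n\int_0^t2\gamma_ne^{-2\gamma_n(t-s)}|\widehat h(s,n)|^2\dd s .
\]
Let $\varphi\ge0$ be supported in $[0,T]$, and let $\mathcal M\varphi$ be
its uncentered Hardy--Littlewood maximal function. Each kernel
$2\gamma_ne^{-2\gamma_nt}$ is nonincreasing on $[0,\infty)$ and has
integral at most one. Hence, for every sample point,
\[
 \int_0^TV\varphi\dd t
 =\sum_n\int_0^T|\widehat h(s,n)|^2
   \int_s^T2\gamma_ne^{-2\gamma_n(t-s)}\varphi(t)\dd t\dd s
 \le\int_0^T\|h(s)\|_2^2\,\mathcal M\varphi(s)\dd s .
\]
The operator $\mathcal M$ is bounded on the dual of $L^{p/2}(\R)$. Thus
$\int_0^TV^{p/2}\dd t\le C\int_0^T\|h\|_2^p\dd s$. Integration in $(t,x)$
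completes the proof.
\end{proof}

\begin{lemma}\label{lem:linear}
There is $T_0\in(0,1]$ with the following property. Put $I=[0,T_0]$. Let
$f\in L^p(\Omega;L^2)$ be $\cF_0$-measurable, let
$G\in L^p(\Omega;L^{p'}(I))$ be progressively measurable, and set
\[
 \widehat y(t,n)=U_n(t)\Bigl(\widehat f(n)
 +\int_0^t\overline{U_n(s)}\,\widehat G(s,n)\dd s\Bigr).
\]
Then $y\in X(I)$ almost surely, and
\begin{gather}
 \E\|y\|_{X(I)}^p\le C\,\E\|f\|_2^p+C\,\E\|G\|_{L^{p'}(I)}^p,
 \label{linear}\\
 \|y(t)\|_2^2=\|f\|_2^2+2\Re\int_0^t\langle G,y\rangle\dd s .\label{mass}
\end{gather}
\end{lemma}

\begin{proof}
As before, we may assume that there are finitely many modes. The left
side of \eqref{linear} is then finite. Since $|U_n|=1$, identity
\eqref{mass} holds pathwise, and it implies
\[
 \sup_I\|y\|_2\le\|f\|_2+\|G\|_{L^{p'}(I)}+\|y\|_{Y(I)} .
\]
It\^o's formula gives
\[
 \mathrm d\widehat y(n)=\bigl(-(i|n|^2+\gamma_n)\widehat y(n)
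 +\widehat G(n)\bigr)\dd t+i\sqrt{2\gamma_n}\,\widehat y(n)\dd\beta_n .
\]
Equivalently,
\begin{equation}\label{ito}
 y(t)=D(t)f+\int_0^tD(t-s)G(s)\dd s+Z[y](t).
\end{equation}
Lemmas~\ref{lem:strichartz} and~\ref{lem:convolution} bound the $Y$ norm
of the three terms. Together with the bound for the supremum, they give
\[
 \E\|y\|_{X(I)}^p\le C\,\E\|f\|_2^p+C\,\E\|G\|_{L^{p'}(I)}^p
 +CT_0\,\E\|y\|_{X(I)}^p .
\]
Choose $CT_0\le1/2$.
\end{proof}

If $\sigma$ is a finite stopping time, the processes
$\beta_n(\sigma+\cdot)-\beta_n(\sigma)$ are independent
$(\cF_{\sigma+t})$-Brownian motions. Lemmas~\ref{lem:convolution}
and~\ref{lem:linear} therefore hold from time $\sigma$, with the same
constants. The coefficientwise identity \eqref{ito} also holds from time
$\sigma$, on intervals of any length.

\section{Local solutions and pathwise uniqueness}\label{sec:local}

We truncate the nonlinearity according to the accumulated critical norm,
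following de Bouard and Debussche \cite{dBD}. Let
$\zeta:[0,\infty)\to[0,1]$ be a nonincreasing Lipschitz function, equal
to one on $[0,1]$ and to zero on $[2,\infty)$. For $\eta>0$ put
\[
 a_u(t)=\|u\|_{Y([0,t])},\qquad \zeta_u=\zeta(a_u/\eta),\qquad
 F_\eta(u)=\zeta_uF(u).
\]
The proof of the next lemma is the one in \cite[Lemma~3.1]{LXYZ}, with
different exponents.

\begin{lemma}\label{lem:cutoff}
For $I=[0,T]$ and $u,v\in Y(I)$,
\[
 \|F_\eta(u)-F_\eta(v)\|_{L^{p'}(I)}\le C\eta^{p-2}\|u-v\|_{Y(I)} .
\]
\end{lemma}

\begin{proof}
By symmetry, it is enough to consider the times at which $a_u\le a_v$.
There the difference equals
$\zeta_v(F(u)-F(v))+(\zeta_u-\zeta_v)F(u)$. The first term is supported
where $a_u\le a_v<2\eta$. The restrictions of $u$ and $v$ to this set
have $Y$ norm at most $2\eta$, so \eqref{Fdiff} applies. The second term
is supported where $a_u<2\eta$. On this set $F(u)$ has $L^{p'}$ norm at
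most $(2\eta)^{p-1}$, and
$|\zeta_u-\zeta_v|\le C\eta^{-1}\|u-v\|_{Y(I)}$.
\end{proof}

\begin{proposition}\label{prop:local}
For every $u_0\in L^2(\T^d)$ and either sign of $\mu$, there are a
stopping time $\tau>0$ and a solution on $[0,\tau)$. The solution
conserves mass, and $\|u\|_{Y([0,\tau))}=\infty$ almost surely on
$\{\tau<\infty\}$.
\end{proposition}

\begin{proof}
Let $f$ be a bounded $\cF_0$-measurable datum. Map an adapted process
$u\in L^p(\Omega;X([0,T_0]))$ to the process $y$ of
Lemma~\ref{lem:linear} with $G=-iF_\eta(u)$. By \eqref{linear} and
Lemma~\ref{lem:cutoff}, this map is a contraction for a small $\eta$
independent of $f$. The factor $\zeta_u$ is real, so \eqref{mass} shows
that the fixed point conserves mass. It solves \eqref{mild} up to the
positive stopping time
\[
 \sigma_1=T_0\wedge\inf\{t:a_u(t)\ge\eta\}.
\]
Start with $f=u_0$, repeat the construction from $u(\sigma_1)$, and
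continue. This gives stopping times $\sigma_k\uparrow\tau$ and a solution
on $[0,\tau)$. If $\tau<\infty$, only finitely many steps have length
$T_0$. Each remaining step adds $\eta^p$ to $\|u\|_{Y([0,\tau))}^p$.
\end{proof}

\begin{lemma}\label{lem:difference}
There are $\eta>0$ and $C_2<\infty$ with the following property. Let
$u,\widetilde u$ be global solutions with data $u_0,\widetilde u_0$. Put
$s_0=0$ and
\[
 s_{k+1}=(s_k+T_0)\wedge\inf\bigl\{t\ge s_k:
 \|u\|_{Y([s_k,t])}^p+\|\widetilde u\|_{Y([s_k,t])}^p\ge\eta^p\bigr\}.
\]
Then
\begin{equation}\label{steps}
 d_k:=\bigl(\E\|u-\widetilde u\|_{X([s_k,s_{k+1}])}^p\bigr)^{1/p}
 \le C_2^{k+1}\|u_0-\widetilde u_0\|_2 .
\end{equation}
In particular, global solutions are pathwise unique.
\end{lemma}

\begin{proof}
Put $d_{-1}=\|u_0-\widetilde u_0\|_2$. Apply Lemma~\ref{lem:linear} from
time $s_k$, with datum $u(s_k)-\widetilde u(s_k)$ and
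\[
 G=-i\mathbf 1_{[s_k,s_{k+1}]}\bigl(F(u)-F(\widetilde u)\bigr).
\]
The resulting process equals $u-\widetilde u$ on $[s_k,s_{k+1}]$. The
$L^{p'}$ norm of $G$ is bounded, so each $d_k$ is finite by induction.
Now \eqref{Fdiff} gives $d_k\le Cd_{k-1}+C\eta^{p-2}d_k$, and
\eqref{steps} follows for small $\eta$. On $\{s_k\le T\}$ we have
\begin{equation}\label{count}
 k\le T/T_0+\eta^{-p}
 \bigl(\|u\|_{Y([0,T])}^p+\|\widetilde u\|_{Y([0,T])}^p\bigr).
\end{equation}
Thus $s_k\to\infty$ almost surely, and uniqueness follows from
\eqref{steps}.
\end{proof}

\section{Dissipation bounds and global continuation}\label{sec:global}

We first show that small dissipation on a short interval bounds the
critical norm. This is the only step that uses the large-data theory of
the undamped equation.

\begin{lemma}\label{lem:small}
For $M<M_*$ there are $A,\eps_0,\theta>0$ with the following property.
Let $J$ be a compact interval, and let $v\in X(J)$ solve
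$\partial_tv=(i\Delta-\Gamma)v-iF(v)+R$. If
\[
 \sup_J\|v\|_2^2\le M,\qquad \|R\|_{\cN(J)}\le\eps_0,\qquad
 |J|+\int_J\|\Gamma^{1/2}v\|_2^2\dd t\le\theta^2,
\]
then $\|v\|_{Y(J)}\le A+1$.
\end{lemma}

\begin{proof}
Take $A=A(M)$ from Lemma~\ref{lem:undamped} and the corresponding
$\eps_0$ from Lemma~\ref{lem:stability}. Let $c,K_0$ be given by
Lemma~\ref{lem:undamped} with $\eps=\eps_0/2$. We require
$\theta<\min\{1,c,\eps_0,1/\omega(K_0)\}$ and assume that $|J|>0$. Since
$\theta/|J|\ge1/\theta>\omega(K_0)$, there is $K\ge K_0$ such that
\begin{equation}\label{Kchoice}
 |J|\,\omega(K)=\theta .
\end{equation}

Choose $s\in J$ with $\|\Gamma^{1/2}v(s)\|_2^2\le\theta^2/|J|$. Outside
$[-K,K]^d$ we have $1+\gamma_n\ge\omega(K)/\kappa$. Therefore
\begin{equation}\label{tail}
 \|(1-P_K)v(s)\|_2^2
 \le\frac{\kappa}{\omega(K)}\Bigl(M+\frac{\theta^2}{|J|}\Bigr)
 \le\kappa(M+1)\theta .
\end{equation}
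Let $w$ be given by Lemma~\ref{lem:undamped} with $\phi=P_Kv(s)$ and with
the time origin moved to $s$. It is defined on all of $J$, because
$|J|\ell(K)\le\theta\le c$. Assumption~\ref{ass} gives
\[
 \gamma_n\le\kappa\,\omega(K)\Bigl(1+\frac{(2+|n|)^2}{K^2}\Bigr)
 \le\kappa\,\omega(K)\Bigl(3+\frac{2|n|^2}{K^2}\Bigr).
\]
By \eqref{w:bounds} and \eqref{Kchoice},
\begin{equation}\label{wdiss}
 \int_J\|\Gamma^{1/2}w\|_2^2\dd t\le5\kappa A^2\theta .
\end{equation}
Take $\theta$ so small that the right sides of \eqref{tail} and
\eqref{wdiss} are at most $\eps_0^2/4$. Then every hypothesis of
Lemma~\ref{lem:stability} holds on $J$, and
$\|v\|_{Y(J)}\le\|w\|_{Y(J)}+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:damped}]
Fix $M'\in(M,M_*)$. Let $A,\eps_0,\theta$ be the constants of
Lemma~\ref{lem:small} for $M'$, and put
\[
 k_1=1+\frac{1+M'}{\theta^2},\qquad B=2+(A+1)k_1^{1/p}.
\]
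Suppose that $\|u\|_{Y(I)}>B$, and decrease $b$ until $\|u\|_{Y(I)}=B$.
By Lemma~\ref{lem:strichartz}, the function $v=u-z$ belongs to $X(I)$. It
solves
\[
 \partial_tv=(i\Delta-\Gamma)v-iF(v)+R,\qquad
 R=i\bigl(F(v)-F(u)\bigr),\qquad v(a)=f .
\]
For $\delta\le1$ we have $\|v\|_{Y(I)}\le B+1$ and
$\|R\|_{L^{p'}(I)}\le C(2B+1)^{p-2}\delta$. Choose $\delta$ so small that
\[
 \|R\|_{L^{p'}(I)}\le\eps_0,\qquad 2(B+1)\|R\|_{L^{p'}(I)}\le M'-M .
\]
Since $\Re\langle iF(v),v\rangle=0$, identity \eqref{dissipation} gives
\[
 \|v(t)\|_2^2+2\int_a^t\|\Gamma^{1/2}v\|_2^2\dd s\le M',\qquad t\in I .
\]
Thus $I$ is a union of at most $k_1$ intervals to which
Lemma~\ref{lem:small} applies. It follows that
$\|u\|_{Y(I)}\le(A+1)k_1^{1/p}+\delta\le B-1$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:continuation}
If $\|u_0\|_2^2\le M<M_*$, the solution of Proposition~\ref{prop:local}
is global and satisfies \eqref{expmoment}.
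\end{proposition}

\begin{proof}
Let $h=u$ on $[0,\tau)$ and $h=0$ afterwards. This process is
progressively measurable, and $\|h\|_2^2\le M$. For a finite stopping
time $\rho$, let $Z_\rho$ be the convolution \eqref{Zdef} with the
integrals taken from $\rho$. Apply Lemma~\ref{lem:convolution} from time
$\rho$ to $\mathbf 1_Sh$, for each $S\in\cF_\rho$. This gives
\begin{equation}\label{conditional}
 \E\bigl[\|Z_\rho\|_{Y([\rho,\rho+s])}^p\,\big|\,\cF_\rho\bigr]
 \le CM^{p/2}s,\qquad s>0 .
\end{equation}
Let $B,\delta$ be as in Proposition~\ref{prop:damped}. Define $\rho_0=0$
and
\[
 \rho_{k+1}=(\rho_k+1)\wedge
 \inf\{t\ge\rho_k:\|Z_{\rho_k}\|_{Y([\rho_k,t])}\ge\delta\}.
\]
Let $\rho_k\le b\le\rho_{k+1}$ and $b<\tau$. By \eqref{ito}, the path of
$u$ satisfies \eqref{damped} on $[\rho_k,b]$, with $f=u(\rho_k)$ and
$z=Z_{\rho_k}$. Hence $\|u\|_{Y([\rho_k,b])}\le B$. Summing over $k$, we
obtain
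\begin{equation}\label{pathbound}
 \|u\|_{Y([0,T\wedge\tau))}^p\le B^p\,\#\{k\ge0:\rho_k\le T\}.
\end{equation}

By \eqref{conditional} and Markov's inequality, there is $C_M\ge1$ such
that
\[
 \PP(\rho_{k+1}-\rho_k\le s\mid\cF_{\rho_k})\le C_Ms,\qquad s>0 .
\]
Integration against $\lambda e^{-\lambda s}\dd s$ gives
$\E[e^{-\lambda(\rho_{k+1}-\rho_k)}\mid\cF_{\rho_k}]\le C_M/\lambda$.
Iterating and taking $\lambda=k/T$, we find
\[
 \PP(\rho_k\le T)\le e^{\lambda T}\Bigl(\frac{C_M}\lambda\Bigr)^k
 =\Bigl(\frac{eC_MT}k\Bigr)^k .
\]
The right side of \eqref{pathbound} is therefore finite almost surely and
has exponential moments of every order, with bounds independent of $u_0$.
Proposition~\ref{prop:local} gives $\PP(\tau\le T)=0$ for every $T$, and
\eqref{expmoment} follows.
\end{proof}

\begin{proof}[Completion of Theorem~\ref{thm:global}]
Existence, mass conservation and \eqref{expmoment} follow from
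Propositions~\ref{prop:local} and~\ref{prop:continuation}. Uniqueness is
in Lemma~\ref{lem:difference}. By \eqref{count} and \eqref{expmoment},
\[
 \PP(s_k\le T)\le C(M,T,a)e^{-ak}\qquad\text{for every }a>0 .
\]
H\"older's inequality and \eqref{steps} give
\begin{align*}
 \bigl(\E\|u-\widetilde u\|_{X([0,T])}^2\bigr)^{1/2}
 &\le\sum_{k\ge0}\PP(s_k\le T)^{1/2-1/p}\,d_k\\
 &\le C(M,T,a)\,\|u_0-\widetilde u_0\|_2
   \sum_{k\ge0}C_2^{k+1}e^{-a(1/2-1/p)k}.
\end{align*}
The series converges for large $a$. This proves \eqref{lipschitz}.
\end{proof}

\section{Instability for sublogarithmic rates}\label{sec:sharp}

In this section $d=2$ and $\gamma_n=o(\log|n|)$. We show that the noise
is too weak to affect the unstable solutions of Herr and Kwak. The first
step is a polynomial bound for the $H^1$ norm.

\begin{lemma}\label{lem:smooth}
There is $m_0\in(0,1]$ such that, for $f\in H^3(\T^2)$ with
$\|f\|_2\le m_0$, equation \eqref{snls} has a unique solution in
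$C([0,\infty);H^3)$. It conserves mass, and for $R>0$,
\begin{equation}\label{Hone}
 \PP\Bigl(\sup_{t\le1}\log(2+\|u(t)\|_{H^1})>R\Bigr)
 \le\frac CR\log(2+\|f\|_{H^1}).
\end{equation}
\end{lemma}

\begin{proof}
The multipliers $U_n(t)$ define a strongly continuous family of unitary
operators on the algebra $H^3$. A pathwise contraction in \eqref{mild}
gives a unique maximal solution, which is adapted and conserves mass. Put
\[
 \mathcal P(u)=\frac\mu4\|u\|_{L^4}^4,\qquad
 H=3+\frac12\|\nabla u\|_2^2+\mathcal P(u).
\]
If $m_0$ is small, the Gagliardo--Nirenberg inequality shows that
$H\ge2$ and that $H$ is comparable to $1+\|u\|_{H^1}^2$.

Up to the exit times from balls of $H^3$, the solution is an
$H^1$-valued semimartingale, and It\^o's formula applies to $H$. The
Hamiltonian drift contributes zero. The noise does not change the kinetic
energy, since it preserves each $|\widehat u(n)|$. The drift of $H$ is
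therefore
\[
 -\Re\langle F(u),\Gamma u\rangle+\sum_n\gamma_n\,
 \mathcal P''(u)\bigl[i\widehat u(n)e_n,i\widehat u(n)e_n\bigr].
\]
Its absolute value is at most
$\|u\|_{L^6}^3\|\Gamma u\|_2+C\|\Gamma^{1/2}u\|_2^2$. We have
$\|u\|_{L^6}^3\le C\|u\|_{H^1}^2$. Since $\gamma_n\le C\log(2+|n|)$,
splitting at frequency $2+\|u\|_{H^1}$ gives
$\|\Gamma u\|_2\le C\log H$. The drift is thus at most $CH\log H$.

The logarithm is concave, so the stopped process $e^{-Ct}\log H(t)$ is a
nonnegative supermartingale. Its maximal inequality gives \eqref{Hone} up
to the lifetime. It also shows that the $H^1$ norm stays bounded on
bounded time intervals. Finally, the Brezis--Gallou\"et inequality
\cite{BG} gives
\[
 \|F(u)\|_{H^3}\le C(1+\|u\|_{H^1}^2)\,\|u\|_{H^3}\log(2+\|u\|_{H^3}).
\]
Together with \eqref{mild}, this excludes blow-up of the $H^3$ norm.
\end{proof}

We use the following result \cite[Theorem~1.5]{HK2}. There are smooth
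functions $\psi_N$, indexed by dyadic $N\ge2$, with $\|\psi_N\|_2$
bounded above and below by positive constants and
$\|\psi_N\|_{H^1}\le N^{C_0}$. For every sufficiently small $\lambda>0$
and every $T>0$, the solution $w_N$ of \eqref{nls} with datum
$\lambda\psi_N$ satisfies
\begin{equation}\label{HKexample}
 \bigl\|w_N-\lambda e^{-3i\mu\lambda^2t\log N}e^{it\Delta}\psi_N
 \bigr\|_{X(J_N)}\longrightarrow0,\qquad J_N=[0,T/\log N].
\end{equation}

\begin{lemma}\label{lem:negligible}
Fix $T>0$ and a small $\lambda>0$. Let $u_N$ be the solution of
Lemma~\ref{lem:smooth} with datum $\lambda\psi_N$. Then
$\|u_N-w_N\|_{X(J_N)}\to0$ in probability.
\end{lemma}

\begin{proof}
Let $\eps>0$, and let $N$ be so large that $J_N\subset[0,1]$. By
\eqref{Hone} and conservation of energy for $w_N$, there are $a\ge C_0$,
independent of $N$, and events $\Omega_N$ of probability at least
$1-\eps$ on which
\[
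 \sup_{J_N}\bigl(\|u_N\|_{H^1}+\|w_N\|_{H^1}\bigr)\le N^a .
\]
Put $K=N^{4a}$ and $y=u_N-w_N$. Sobolev's inequality gives
\begin{equation}\label{sobolev}
 \|(1-P_K)g\|_2+\|(1-P_K)g\|_{L^4(\T^2)}\le CK^{-1/2}\|g\|_{H^1}.
\end{equation}
Hence $\|(1-P_K)y\|_{X(J_N)}\le CN^{-a}$ on $\Omega_N$.

From now on constants may depend on $a$ and $T$. Since
$|J_N|\log K=4aT$, Lemma~\ref{lem:free} shows that $e^{it\Delta}P_K$ maps
$L^2$ boundedly to $X(J_N)$. By duality and the halving argument of
Lemma~\ref{lem:strichartz}, its Duhamel operator maps $\cN$ boundedly to
$X$ on subintervals of $J_N$. The first of these bounds, with
\eqref{sobolev} and \eqref{HKexample}, also gives $\|w_N\|_{Y(J_N)}\le C$.

The It\^o form of the equation yields
\[
 P_Ky(t)=-i\int_0^te^{i(t-s)\Delta}P_K\bigl(F(u_N)-F(w_N)\bigr)\dd s
 +\Xi(t),
\]
where
\[
 \Xi(t)=-\int_0^te^{i(t-s)\Delta}\Gamma P_Ku_N\dd s
 +i\sum_{|n|_\infty\le K}\sqrt{2\gamma_n}\,e_n
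 \int_0^te^{-i(t-s)|n|^2}\widehat u_N(s,n)\dd\beta_n(s).
\]
The hypothesis on the rates gives
\[
 q_N:=|J_N|\max_{|n|_\infty\le K}\gamma_n\longrightarrow0 .
\]
By conservation of mass, the first term of $\Xi$ has $X(J_N)$ norm at
most $Cq_N$. For the second term, Doob's inequality bounds the second
moment of the $C(J_N;L^2)$ norm by $Cq_N$. The Burkholder--Davis--Gundy
inequality at each $(t,x)$ bounds the fourth moment of its $Y(J_N)$ norm
by $Cq_N^2$. Thus $\xi_N:=\|\Xi\|_{X(J_N)}+N^{-a}\to0$ in probability.

Let $J=[t_0,t_1]\subset J_N$. Restarting the formula for $P_Ky$ at $t_0$
replaces $\Xi(t)$ by $\Xi(t)-e^{i(t-t_0)\Delta}\Xi(t_0)$. On $\Omega_N$
we obtain
\[
 \|y\|_{X(J)}\le C\bigl(\|y(t_0)\|_2+\xi_N\bigr)
 +C\bigl(\|w_N\|_{Y(J)}+\|y\|_{Y(J)}\bigr)^2\|y\|_{Y(J)} .
\]
This has the form \eqref{twosided}, and $y(0)=0$. The iteration in the
proof of Lemma~\ref{lem:stability}, used forward only, gives
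$\|y\|_{X(J_N)}\le C\xi_N$ on $\Omega_N$ whenever $\xi_N$ is below a
constant independent of $N$. Since $\eps$ is arbitrary, the lemma
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Choose $\lambda>0$ so small that \eqref{HKexample} holds for amplitudes
up to $2\lambda$ and $2\lambda\sup_N\|\psi_N\|_2\le\min\{m,m_0\}$. Put
\[
 c=\lambda\inf_N\|\psi_N\|_2,\qquad
 \lambda_j=\lambda(1+1/j),\qquad
 T_j=\frac{\pi}{3(\lambda_j^2-\lambda^2)} .
\]
At time $T_j/\log N$, the explicit functions in \eqref{HKexample} with
amplitudes $\lambda$ and $\lambda_j$ have opposite phases. Their $L^2$
distance is $(\lambda+\lambda_j)\|\psi_N\|_2\ge2c$.

For each $j$, use \eqref{HKexample} and Lemma~\ref{lem:negligible} to
choose $N_j$ with two properties. First, $t_j=T_j/\log N_j\le1/j$.
Second, with probability at least $1-1/j$, the solutions of \eqref{snls}
with data
\[
 f_j=\lambda\psi_{N_j},\qquad \widetilde f_j=\lambda_j\psi_{N_j}
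\]
are within $c/2$ in $L^2$ of the respective explicit functions at time
$t_j$. On this event $\|u_j(t_j)-\widetilde u_j(t_j)\|_2\ge c$. Both data
have norm at most $m$, and $\|f_j-\widetilde f_j\|_2\le m/j$.
\end{proof}

\end{document}
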